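\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\hh}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\mathrm d}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\negl}{\mathrm{negl}}

\title{Sharp moment asymptotics and the limiting height field\\ for the critical two-dimensional KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

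\begin{document}
\maketitle

\begin{abstract}\noindent
We consider the two-dimensional KPZ equation with noise mollified on scale $\eps$ and coupling constant in the critical window. There the exponential of the solution converges to the critical stochastic heat flow, a singular random measure. We prove that the solution itself, shifted by $\frac12\log\log\eps^{-2}$, converges in law to a non-degenerate random distribution, and that this distribution and the heat flow determine each other. We also prove that for every real $p$, the $p$-th moment of the average of the heat flow over a ball of radius $\rho$ is asymptotic to a positive constant times $(\log\rho^{-2})^{p(p-1)/2}$. Both results come from an effective rate equation of the kind used for coalescing random walks.
\end{abstract}

\section{Introduction}

The \emph{Kardar--Parisi--Zhang} (KPZ) equation models a randomly growing surface. In two space dimensions it is ill-posed, so one mollifies the noise on a scale $\eps$ and sends the coupling constant $\beta$ to zero together with $\eps$. The exponential $u_\eps=e^{h_\eps}$ of the solution solves the stochastic heat equation. For $\beta=2\pi\hat\beta/|\log\eps|$, Caravenna, Sun and Zygouras \cite{CSZ17} found the transition
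\begin{equation}
u_\eps(t,x)\Longrightarrow
\begin{cases}
\text{a log-normal variable with log-variance }\log\frac1{1-\hat\beta}, & \hat\beta<1,\\
0, & \hat\beta\ge1.
\end{cases}
\end{equation}
Below the transition the height field is well understood. After the tightness result of Chatterjee and Dunlap \cite{CD20}, it was shown in \cite{Gu20} for small $\hat\beta$, and in \cite{CSZ20} for all $\hat\beta<1$, that $\beta^{-1/2}(h_\eps-\E h_\eps)$ converges to a Gaussian field.

In a window around $\hat\beta=1$, the integer moments of spatial averages of $u_\eps$ converge \cite{BC98,CSZ19,GQT21}. The limiting random measure is the \emph{critical stochastic heat flow} (SHF). It was constructed from directed polymers in \cite{CSZ23}, and Tsai \cite{Tsa24} proved that $u_\eps$ converges to it. The SHF is singular with respect to Lebesgue measure \cite{CSZ25}, so its logarithm has no direct meaning. The construction of the corresponding critical KPZ field was therefore left open; see for instance the introduction of \cite{GN25}.

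Recent work has focused on the average $Z^\rho$ of the SHF over a ball of small radius $\rho$. For integers $N\ge2$, Liu and Zygouras \cite{LZ26} proved
\begin{equation}\label{LZ}
c\,(\log\rho^{-1})^{\binom N2}\le\E[(Z^\rho)^N]\le(\log\rho^{-1})^{\binom N2+o(1)}.
\end{equation}
They asked whether sub-logarithmic corrections are present, and conjectured that the exponent persists for $N\in[0,1]$. Gu and Tsai \cite{GT26} proved a central limit theorem for $\log Z^\rho$ with centering $-\frac{1+o(1)}2\log\log\rho^{-1}$. Fractional moments have since been estimated by Huang \cite{Hua26} and by Berger, Turchi and Zygouras \cite{BTZ26}. Related results are the logarithmic intermittency of Ganguly and Nam \cite{GN26} and the moment comparisons of Liu and Xie \cite{LX26}.

The exponent $\binom N2$ also governs the probability that $N$ marginally recurrent random walks do not collide. Yu \cite{Yu25} obtained the sharp asymptotics of that probability for heavy-tailed walks from an effective rate equation, building on \cite{BK00,LTZ18}. We carry this method over to the heat equation, with $N$ replaced by a complex number. This gives the exact asymptotics of all real moments and a construction of the critical KPZ field.

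\medskip\noindent{\bf Notation.} We write $g_s(x)=(2\pi s)^{-1}e^{-|x|^2/2s}$ and
\[
l(r):=\log(e+1/r),\qquad \binom z2:=\frac{z(z-1)}2,\qquad z=p+iq\in\mathbb C .
\]
Expectation over the noise is $\E$, with norms $\|\cdot\|_n$. Expectation over Brownian paths is $\bE$. Constants $C$ may depend on the fixed data, such as the time $t$, the mollifiers and the order of a moment, but never on $\eps$ or on the scales $r,T,\rho$. Estimates are stated for $\eps$ small enough in terms of the fixed data.

\subsection{Model and main result}

Fix a probability density $\varphi\in C_c^\infty(\R^2)$. Let $\xi_\eps$ be space-time white noise convolved in space with $\eps^{-2}\varphi(\cdot/\eps)$. Its spatial covariance is $\delta_\eps=\eps^{-2}\Phi(\cdot/\eps)$, where $\Phi(x)=\int\varphi(x+y)\varphi(y)\di y$. Fix $\beta_0\in\R$ and set
\begin{equation}\label{beta}
\beta=\frac{2\pi}{|\log\eps|}+\frac{2\pi\beta_0}{|\log\eps|^2}.
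\end{equation}
Let $u_\eps$ be the It\^o solution of $\partial_tu=\frac12\Delta u+\sqrt\beta\,u\,\xi_\eps$ with $u(0,\cdot)=1$. Then $h_\eps:=\log u_\eps$ solves
\begin{equation}\label{kpz}
\partial_th=\tfrac12\Delta h+\tfrac12|\nabla h|^2+\sqrt\beta\,\xi_\eps-\tfrac12\beta\delta_\eps(0),\qquad h(0,\cdot)=0.
\end{equation}

We use one result about the SHF. By \cite{Tsa24}, the fundamental solution of the heat equation above converges in law, as a continuous process with values in the measures on $\R^2\times\R^2$ under the vague topology, to the SHF with a parameter $\theta$ determined by $\varphi$ and $\beta_0$. The first moment is the heat kernel both before and after the limit. Let $Z_t(\di x)$ be the SHF started from Lebesgue measure. Skorokhod's theorem and a first moment approximation show that, along any sequence $\eps\to0$, we can couple the processes so that
\begin{equation}\label{couple}
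\int f(x)u_\eps(t,x)\di x\longrightarrow\int f\,\di Z_t\quad\text{in probability, for all }t>0,\ f\in L^1(\R^2).
\end{equation}

Let $\nu$ be a bounded probability density with compact support, and put
\[
\nu_\rho:=\rho^{-2}\nu(\cdot/\rho),\qquad Z_t^\rho:=\nu_\rho*Z_t .
\]
The uniform density on the unit disc gives the ball averages of \eqref{LZ}. We start with the one-point results, and then state our main result, Theorem~\ref{T:kpz}.

\begin{theorem}[Moment asymptotics]\label{T:mom}
Fix $t>0$. There is an analytic function $\Psi$ on the strip $\{|q|<1\}$, strictly positive on $\R$ and depending only on $t$ and $\theta$, such that the following hold locally uniformly in the strip.\\
{\rm(1)} As $\eps\to0$,
\[
\E[u_\eps(t,0)^z]=l(\eps^2)^{\binom z2}\big(\Psi(z)+o(1)\big).
\]
{\rm(2)} As $\rho\to0$, with $\ell=l(\rho^2)$,
\[
\E[Z_t^\rho(0)^z]=\ell^{\binom z2}\Big(\Psi(z)+O\big(\ell^{-(1-q^2)/2}\log^2\ell\big)\Big).
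\]
\end{theorem}

\begin{corollary}[One-point distribution]\label{C:llt}
Let $(Y,\ell)$ be either $(u_\eps(t,0),l(\eps^2))$ or $(Z_t^\rho(0),l(\rho^2))$. As $\ell\to\infty$,
\[
\E\log Y=-\tfrac12\log\ell+\Psi'(0)+o(1),\qquad \Var\log Y=\log\ell+(\log\Psi)''(0)+o(1),
\]
and $(\log Y+\frac12\log\ell)/\sqrt{\log\ell}$ is asymptotically standard normal. For every $p\in\R$ and $a<b$,
\begin{equation}\label{llt}
\P\big(\log Y-(p-\tfrac12)\log\ell\in[a,b]\big)\sim\frac{\Psi(p)\,\ell^{-p^2/2}}{\sqrt{2\pi\log\ell}}\int_a^be^{-py}\di y .
\end{equation}
\end{corollary}

\begin{theorem}[The critical KPZ field]\label{T:kpz}
For every $t>0$ there is a stationary random distribution $\hh_t$ on $\R^2$, measurable with respect to $Z_t$, with the following properties. Let $\alpha>0$ and $\ell=l(\rho^2)$.\\
{\rm(1)} As $\eps\to0$, jointly for any finite set of times,
\[
\Big(u_\eps(t,x)\di x,\ h_\eps(t,\cdot)+\tfrac12\log l(\eps^2)\Big)\Longrightarrow(Z_t,\hh_t),
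\]
in the vague topology for the first component and in $H^{-\alpha}_{\rm loc}(\R^2)$ for the second.\\
{\rm(2)} For every $\nu$, $\log Z_t^\rho+\frac12\log\ell\to\hh_t$ in $L^2(\Omega;H^{-\alpha}_{\rm loc})$ as $\rho\to0$.\\
{\rm(3)} If $\nu$ is smooth, then for every $n$ and all small $\rho$,
\begin{equation}\label{commute}
\big\|\nu_\rho*\hh_t(0)-\log Z_t^\rho(0)-\tfrac12\log\ell\big\|_n\le C\ell^{-1/4}.
\end{equation}
In particular $\Var(\nu_\rho*\hh_t(0))=\log\ell+(\log\Psi)''(0)+o(1)$. Almost surely, there is no nonempty open set on which $\hh_t$ is a signed measure.\\
{\rm(4)} If $\nu$ is smooth, then as $\rho\to0$, vaguely in probability,
\[
\ell^{-1/2}\exp\big(\min\{\nu_\rho*\hh_t(x),\,3\log\ell\}\big)\di x\longrightarrow Z_t(\di x).
\]
\end{theorem}

\begin{remark}
Parts (2) and (4) of Theorem~\ref{T:kpz} are a renormalized Cole--Hopf transform and its inverse. In part (1), unlike in the subcritical regime, the fluctuations are not amplified by $\beta^{-1/2}$.
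\end{remark}

\begin{remark}
Theorem~\ref{T:mom} shows that \eqref{LZ} has no sub-logarithmic corrections, and it identifies a limit for moments of every real order, including negative ones. The constant is the same for all $\nu$ and for the solution at a single point. The statement is a mod-Gaussian convergence in the sense of \cite{JKN11}.
\end{remark}

\subsection{Proof strategy}

We first recall the argument of \cite{Yu25} for the non-collision probability. One restarts the walks at an intermediate time. This time is early enough for the walks to forget their positions, and late enough that the slowly varying collision rate has hardly changed. To leading order only one of the $\binom N2$ pairs interacts after the restart, which gives a closed rate equation. Crude a priori bounds make its error integrable, and integration produces the constant.

In our setting the role of time is played by a scale $r$. Put $L_r=l(r+\eps^2)$, and let $M_r(x)$ be the solution at $(t,x)$ with the noise switched off during the last $r$ units of time. The two-body problem has the slowly varying effective rate $4\pi/L_r$. We compare $M_r$ with $M_T$, where $\log(T/r)$ is of order $\sqrt{L_T}$, and write $M_r\approx M_T(1+D)$. Given the earlier noise, $D$ is centered. Its moments are sums over collisions of Brownian bridges, and the terms involving a single pair dominate. Heuristically,
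\[
\E[D^2\mid\text{earlier noise}]\approx\int_r^T\frac{\di s}{4\pi s}\,\frac{4\pi}{L_T}\approx\log\frac{L_r}{L_T}.
\]
A Taylor expansion then gives the rate equation
\begin{equation}\label{heur}
\E[M_r^z]\approx\Big(1+\binom z2\log\frac{L_r}{L_T}\Big)\E[M_T^z].
\end{equation}
The errors are summable over successive scales, which proves Theorem~\ref{T:mom}. The same expansion gives $\log M_r-\log M_T\approx D-\frac12\log(L_r/L_T)$. The field $D$ decorrelates over distances slightly larger than $\sqrt T$, so it disappears under spatial averaging. This proves Theorem~\ref{T:kpz}.

When $z$ is not a positive integer there is no particle representation of $\E[M_r^z]$, so the moment bounds for $D$ must hold conditionally on a rough random field. We deal with this in two moves. We delete the noise in a very short time interval next to the restart, and we time-change the bridges into free Brownian motions. The resulting upper bounds do not depend on the endpoints of the bridges.

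\subsection{Discussion}

To our knowledge, the works cited above give exponents and bounds for the moments of $Z^\rho$, and a limit had been identified only for the second moment. We know of no earlier convergence result for the field $h_\eps$ in the critical window.

Several ingredients have predecessors. Decompositions of the solution along exponentially separated time scales appear in \cite{DG22,CDo24} in the subcritical regime and in \cite{GT26} for the SHF. The expansion into collision blocks, and the chain of kernels that bounds it, follow \cite{CSZ19}; see also \cite{GQT21,CZ23,LZ26}. Ehrhard's inequality is applied to lower tails of convex functions in \cite{PV18}, and negative moments or lower tails of the SHF are studied in \cite{Nak25,LX26}. The passage from mod-Gaussian convergence to \eqref{llt} is as in \cite{DKN15}.

We treat Gaussian noise, flat initial data and finitely many times. We do not characterize $\hh$ by an intrinsic equation, and we do not compute $\Psi$. The width of the strip in Theorem~\ref{T:mom} is dictated by our error term and may not be optimal.

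\medskip\noindent{\bf Organization.} Section~\ref{S:col} contains the collision estimates. Section~\ref{S:step} proves the one-step form of \eqref{heur}. The theorems are deduced in Section~\ref{S:proof}, and negative moments are bounded in Appendix~\ref{S:neg}.

\section{Collisions of Brownian motions}\label{S:col}

From now on $t$ is fixed and $u=u_\eps$. We write $\bar r=r+\eps^2$ and $L_r=l(\bar r)$. All time variables in this section lie in a fixed bounded interval, so that $L_r=\log(1/\bar r)+O(1)$.

\subsection{The effective rate}

Let $X$ be the difference of two independent planar Brownian motions, and put $\Gamma[r,S]=\beta\int_r^S\delta_\eps(X_s)\di s$. We call a measurable family of functions $V_s\ge0$ on $\R^2$ \emph{admissible} if
\[
\|V_s\|_{L^1}\le\beta\quad\text{and}\quad\|V_s\|_{L^\infty}\le\beta\|\Phi\|_{L^\infty}\eps^{-2}\quad\text{for all }s.
\]
The potential $\beta\delta_\eps$ is admissible. If $G$ is Gaussian with covariance $2sI$ and arbitrary mean, and $V$ is one of these functions, then
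\begin{equation}\label{kappa}
\bE V(G)\le\beta\kappa(s),\qquad\kappa(s):=\min\Big\{\frac1{4\pi s},\frac{\|\Phi\|_{L^\infty}}{\eps^2}\Big\}\le\frac C{\bar s}.
\end{equation}
If the mean lies in the support of $\delta_\eps$, then $\bE\delta_\eps(G)\ge\kappa_-(s):=(4\pi s)^{-1}e^{-C\eps^2/s}$. Both kernels satisfy
\begin{equation}\label{intk}
\int_r^S\kappa=\frac1{4\pi}\log\frac{\bar S}{\bar r}+O(1),\qquad\int_r^S\kappa_-=\frac1{4\pi}\log\frac{\bar S}{\bar r}+O(1).
\end{equation}
Define the renewal measure $U=\sum_{m\ge0}\beta^{m+1}\kappa^{*m}$ on $[0,\infty)$, where $\kappa^{*0}$ is the unit mass at $0$. Expand the exponential into time-ordered integrals and apply \eqref{kappa} repeatedly to the last factor. For admissible $V$ and any starting point this gives $\beta\,\bE\exp\int_0^SV_s(X_s)\di s\le U[0,S]$. Decomposing at the first point of the expansion, we get
\begin{equation}\label{two}
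\bE\exp\Big(\int_r^SV_s(X_s)\di s\Big)-1\le\frac{U[0,S]}\beta\int_r^S\bE V_s(X_s)\di s\le U[0,S]\int_r^S\kappa .
\end{equation}

\begin{lemma}[Effective rate]\label{L:rate}
There is $S_0>0$ such that for $S\le S_0$ and $x$ in the support of $\delta_\eps$,
\begin{equation}\label{rate}
\frac{4\pi}{L_S}-\frac C{L_S^2}\le\beta\,\bE_x e^{\Gamma[0,S]}\le U[0,S]\le\frac{4\pi}{L_S}+\frac C{L_S^2}.
\end{equation}
For all bounded $S>0$ we have $U[0,S]\le C/L_S$, and the density of $U$ at $S$ is at most $C/S$.
\end{lemma}

\begin{proof}
By \eqref{beta}, $\beta\log\eps^{-2}=4\pi+O(\beta)$. Hence, by \eqref{intk}, both $J=\beta\int_0^S\kappa$ and $J_-=\beta\int_0^S\kappa_-$ have the form
\[
1-\frac\beta{4\pi}\big(L_S+O(1)\big).
\]
They are smaller than $1$ if $S_0$ is small. The bound $U[0,S]\le\beta/(1-J)$ gives the last inequality in \eqref{rate}. For the first one we use $1_{\{\sum s_i\le S\}}\ge1-\sum s_i/S$ and $s\kappa_-(s)\le1/4\pi$:
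\[
\bE_xe^{\Gamma[0,S]}\ge\sum_{m\ge0}\beta^m\int_{[0,S]^m}1_{\{\sum s_i\le S\}}\prod_{i=1}^m\kappa_-(s_i)\di s_i\ge\frac1{1-J_-}-\frac\beta{4\pi(1-J_-)^2}.
\]

Since $\int_0^\infty e^{-\lambda s}\kappa(s)\di s\le\int_0^{1/\lambda}\kappa+1$, the same computation shows that $\int e^{-\lambda v}U(\di v)\le C$ for a large fixed $\lambda$. Thus $U[0,S]\le C/L_S$ for all bounded $S$. Finally, by symmetry of the convolution and $s\kappa(s)\le1$, we have $S\kappa^{*m}(S)\le m\,\kappa^{*(m-1)}[0,S]$ for $m\ge1$. After summing over $m$, we find that $S$ times the density of $U$ is at most $(U*U)[0,S]\le C$.
\end{proof}

\subsection{Several particles}

Let $B^1,\dots,B^n$ be independent Brownian motions with arbitrary starting points, and let $V^{ij}$ be admissible for each pair $i<j$. Expand
\begin{equation}\label{exp}
\bE\exp\Big(\sum_{i<j}\int_r^SV_s^{ij}(B_s^i-B_s^j)\di s\Big)=1+\sum_{m\ge1}\Sigma_m
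\end{equation}
into time-ordered integrals, in which each time carries the label of a pair. A \emph{block} is a maximal run of consecutive times with the same label, and $\Sigma_m$ is the sum of the terms with $m$ blocks.

\begin{lemma}[Block bounds]\label{L:block}
{\rm(i)} If $\Lambda\ge\max\{2,\log(\bar S/\bar r)\}$, then $\Sigma_m\le(C\Lambda/L_S)^m$ for all $m\ge1$.\\
{\rm(ii)} We have $\sum_m\Sigma_m\le CL_r^C$.
\end{lemma}

\begin{proof}
Fix the times and the labels. Let block $k$ run from $b_k$ to $b_k'$, and put $b_0'=0$. We remove the factors one at a time, starting with the last.

A factor that is not the first of its block costs at most $\beta\kappa(s)$, where $s$ is the time since the preceding factor. The first factor of block $1$ costs at most $\beta\kappa(b_1)$. For the first factor of block $k\ge2$, choose a particle of its pair that does not belong to the pair of block $k-1$. The increment of this particle over $[b_{k-2}',b_k]$ is independent of all earlier factors and of the other paths. So this factor costs at most $\beta\kappa((b_k-b_{k-2}')/2)$.

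Put $a_k=b_k-b_{k-1}'+\eps^2$ and $v_k=b_k'-b_k$. Summing over the labels and over the number of points in each block, we obtain
\begin{equation}\label{chain}
\Sigma_m\le C^m\int\frac{\di a_1}{a_1}\prod_{k=2}^m\frac{\di a_k}{a_{k-1}+v_{k-1}+a_k}\prod_{k=1}^mU(\di v_k).
\end{equation}
The domain is $a_1\ge\bar r$, $\ \eps^2\le a_k\le\bar S$, $\ v_k\le S$ and $\sum a_k\le S+m\eps^2$.

(i) Drop the $v_k$ from the denominators. Their integrals then give $(C/L_S)^m$. Put $\gamma=1/\Lambda$, insert $1\le(\bar S/a_m)^\gamma$, and integrate $a_m,\dots,a_2$ using
\[
\int_0^\infty\frac{b^{-\gamma}\,\di b}{a+b}=\frac\pi{\sin\pi\gamma}\,a^{-\gamma}\le C\Lambda a^{-\gamma}.
\]
The remaining integral is $\int_{\bar r}^\infty(\bar S/a)^\gamma\di a/a\le e\Lambda$.

(ii) For $w\ge\eps^2$ we have
\[
\int_{[0,S]}\frac{U(\di v)}{w+v}\le\frac C{w\,l(w)}.
\]
This follows from Lemma~\ref{L:rate}, by splitting at $v=\sqrt w$ when $w\le1$. Insert $1\le e^{\lambda(S+m\eps^2)}\prod_ke^{-\lambda a_k}$ in \eqref{chain}. If $\lambda\eps^2\le1$, we get, with $C_1$ independent of $\lambda$,
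\begin{equation}\label{chain2}
\Sigma_m\le C_1^me^{\lambda S}\int_{\bar r}^{\bar S}\frac{\di a_1}{a_1}\int\prod_{k=2}^m\frac{e^{-\lambda a_k}\,\di a_k}{(a_{k-1}+a_k)\,l(a_{k-1}+a_k)}.
\end{equation}
We claim that $A\ge1$ and $\lambda$ can be chosen so that
\begin{equation}\label{schur}
\int_0^\infty\frac{e^{-\lambda b}\,l(b)^A}{(a+b)\,l(a+b)}\di b\le\frac{l(a)^A}{2C_1}\quad\text{for all }a>0.
\end{equation}
The function $w\,l(w)$ is increasing, and $-l'(b)\ge1/(4b)$ for $b\le1$. So the range $a<b\le1$ contributes at most $4l(a)^A/A$. The range $b>\max\{a,1\}$ contributes at most $l(a)^A/\lambda$. Since $l(av)\le l(a)(1-\log v)$ for $v\le1$, the range $b\le a$ contributes at most
\[
l(a)^A\cdot\frac1{l(a)}\int_0^1e^{-\lambda av}(1-\log v)^A\di v .
\]
The second factor tends to $0$ uniformly in $a$ as $\lambda\to\infty$, as one sees by treating $a\le\lambda^{-1/2}$ and $a>\lambda^{-1/2}$ separately. Choosing first $A$ and then $\lambda$ proves \eqref{schur}. Now insert $1\le l(a_m)^A$ in \eqref{chain2} and apply \eqref{schur} repeatedly. This gives $\Sigma_m\le C2^{-m}L_r^{A+1}$.
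\end{proof}

\section{The effective rate equation}\label{S:step}

For a continuous path $B$ and a finite union of intervals $I\subset[0,t]$, let
\[
\cE_I(B)=\exp\Big(\sqrt\beta\int_I\xi_\eps(t-s,B_s)\di s-\tfrac12\beta\delta_\eps(0)|I|\Big).
\]
The Feynman--Kac formula states that $u(t,x)=\bE_x\cE_{[0,t]}$. More generally, $\bE_x\cE_I$ is the conditional expectation of $u(t,x)$ given the noise at the times in $t-I$. For fixed paths,
\begin{equation}\label{replica}
\E\prod_{i=1}^n\cE_I(B^i)=\exp\Big(\beta\sum_{i<j}\int_I\delta_\eps(B_s^i-B_s^j)\di s\Big).
\end{equation}
Let $\cG_r$ be generated by the noise up to time $t-r$, and define
\[
M_r(x):=\bE_x\cE_{[r,t]}=g_r*u(t-r,\cdot)(x),\qquad F_r(x):=\log M_r(x)+\tfrac12\log L_r .
\]
Thus $M_0=u(t,\cdot)$ and $F_0=h_\eps(t,\cdot)+\frac12\log l(\eps^2)$.

\subsection{A priori bounds}

\begin{lemma}[Crude moments]\label{L:crude}
Let $Y=M_r(x)$, or let $Y=\nu_\rho*M_0(x)$ and $r=\rho^2\le1$. Then $\E[Y^p]\le CL_r^C$ for every $p\in\R$.
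\end{lemma}

\begin{proof}
By \eqref{replica}, the $n$-th moment of $g_r*u(s,\cdot)(x)$ equals \eqref{exp} with $V^{ij}=\beta\delta_\eps$ and $S=r+s$. Since $\nu_\rho\le Cg_{\rho^2}$, Lemma~\ref{L:block}(ii) bounds the positive moments in both cases. Negative moments follow from Lemma~\ref{L:neg}.
\end{proof}

\begin{lemma}[Mean square approximations]\label{L:L2}
Let $0<T\le t$.\\
{\rm(i)} If $0\le r\le T/2$ and $0<\sigma\le T/2$, then $\|M_r(x)-\bE_x\cE_{[r,T-\sigma]\cup[T,t]}\|_2^2\le CL_r\,l(\sigma)\,\sigma/T$.\\
{\rm(ii)} If $0<r\le t$, then $\|\nu_\rho*(M_0-M_r)(x)\|_2^2\le C\rho^{-2}r\,l(r)$.\\
{\rm(iii)} If $|x|\le\sqrt T$, then $\|M_T(x)-M_T(0)\|_2^2\le CL_T|x|^2/T$.
\end{lemma}

\begin{proof}
(i) The second variable is a conditional expectation of the first. So the squared norm is the difference of their second moments, which by \eqref{replica} equals
\[
\int_{T-\sigma}^T\bE_0\big[e^{\Gamma[r,s]}\,\beta\delta_\eps(X_s)\,e^{\Gamma[T,t]}\big]\di s .
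\]
By \eqref{two}, the conditional expectation of the last factor given the path up to time $s$ is at most $Cl(T-s)$. Expanding the first factor gives
\[
\bE_0\big[e^{\Gamma[r,s]}\beta\delta_\eps(X_s)\big]\le\int_{[0,s-r]}\kappa(s-v)U(\di v)\le\frac{CL_r}s .
\]
Here we used $\kappa(s-v)\le C/s$ for $v\le s/2$, and the density bound of Lemma~\ref{L:rate} for $v>s/2$. It remains to note that $\int_0^\sigma l\le C\sigma l(\sigma)$.

(ii) In the same way, the squared norm equals $\int_0^r\bE[e^{\Gamma[0,s]}\beta\delta_\eps(X_s)e^{\Gamma[r,t]}]\di s$, where now $X$ has a density bounded by $C\rho^{-2}$ at all times. Thus $\bE[e^{\Gamma[0,s]}\beta\delta_\eps(X_s)]\le C\rho^{-2}U[0,s]$, and the last factor costs $Cl(r-s)$.

(iii) We have $|g_T(x-y)-g_T(y)|\le C|x|T^{-1/2}g_{2T}(y)$. By \eqref{two}, $\|g_{2T}*u(t-T,\cdot)(0)\|_2^2\le CL_T$.
\end{proof}

Consider a family of random variables that comes with a large parameter $L$. We call it \emph{tame} if $\|R\|_n\le CL^C$ for every $n$, with $C$ depending on $n$. We call it \emph{negligible}, and write $R=\negl$, if $\|R\|_n\le CL^{-K}$ for every $n$ and $K$. We will use the following consequences of H\"older's inequality and the mean value theorem.
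\begin{itemize}
\item A tame variable times a negligible one is negligible.
\item A tame variable with $\|R\|_1\le C_KL^{-K}$ for every $K$ is negligible.
\item If $Y,Y'>0$, if $Y^{\pm1}$ and $(Y')^{\pm1}$ are tame, and if $Y-Y'=\negl$, then $Y^z-(Y')^z$ and $\log Y-\log Y'$ are negligible, locally uniformly in $z$.
\end{itemize}

\subsection{One step}

We call $(r,T)$ a \emph{step} if $0\le r<T$, if $T$ is small enough in terms of the fixed data, and if
\[
\sqrt L\le\Lambda\le5\sqrt L,\qquad\text{where}\quad L:=L_T,\quad\Lambda:=\log(\bar T/\bar r).
\]
In a step, $L_r=L+\Lambda+O(1)$, and hence
\begin{equation}\label{logL}
\log(L_r/L_T)=\Lambda/L+O(1/L)=O(L^{-1/2}).
\end{equation}
Set $\eta(L)=L^{-1}\log^2L$. Terms written as $O(\cdot)$ are bounded deterministically.

\begin{proposition}[One-step decomposition]\label{P:step}
For a step $(r,T)$ there are $\cG_r$-measurable variables $D(x)>-1$ such that $(1+D(x))^{\pm1}$ are tame and, uniformly in $x$,\\
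{\rm(a)} $M_r(x)=M_T(x)(1+D(x))+\negl$;\\
{\rm(b)} $\E[D(x)\mid\cG_T]=0$, and $0\le\E[D(x)^n\mid\cG_T]\le CL^{-\lceil n/2\rceil/2}$ for each $n\ge2$;\\
{\rm(c)} $\E[D(x)^2\mid\cG_T]=\log(L_r/L_T)+O(\eta(L))+\negl$;\\
{\rm(d)} $\E[D(x)D(x')\mid\cG_T]=\negl$, uniformly over $|x-x'|\ge L^2\sqrt T$.
\end{proposition}

\begin{proof}
Let $\sigma=Te^{-\log^2L}$. Since $L$ is large, $2\bar r\le\sigma\le T/2$. Define
\[
1+D(x):=\frac{\bE_x\cE_{[r,T-\sigma]\cup[T,t]}}{M_T(x)}.
\]
The numerator is a conditional expectation of $M_r(x)$. So tameness follows from Lemma~\ref{L:crude} and Jensen's inequality, and (a) follows from Lemma~\ref{L:L2}(i).

Conditioning on the position of the path at time $T$ gives
\begin{equation}\label{Dformula}
D(x)=\int\mu_x(\di y)\,\bE_{x\to y}\big[\cE_{[r,T-\sigma]}-1\big],\qquad\mu_x(\di y):=\frac{g_T(x-y)u(t-T,y)}{M_T(x)}\di y ,
\end{equation}
where $\bE_{x\to y}$ refers to the Brownian bridge of duration $T$. The probability measure $\mu_x$ is $\cG_T$-measurable, and the noise in $\cE_{[r,T-\sigma]}$ is independent of $\cG_T$. In particular $\E[D(x)\mid\cG_T]=0$. Also
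\begin{equation}\label{far}
\mu_x\big(\{y:|y-x|>L\sqrt T\}\big)=\negl,
\end{equation}
because this quantity times $M_T(x)$ is tame and has mean $e^{-L^2/2}$.

\smallskip\noindent{\it Step 1: the time change.}
Consider independent bridges from $x_i$ to $y_i$, for $1\le i\le n$. They can be written as
\[
x_i+\frac sT(y_i-x_i)+c(s)B^i_{\tau(s)},\qquad c(s)=1-\frac sT,\qquad\tau(s)=\frac s{c(s)},
\]
with independent standard Brownian motions $B^i$. Let $d^{ij}(s)$ be the difference of the deterministic parts of bridges $i$ and $j$. Since $\di\tau=c^{-2}\di s$, the interaction of these two bridges during $[r,T-\sigma]$ equals $\int V^{ij}_\tau(B^i_\tau-B^j_\tau)\di\tau$, where
\[
V^{ij}_{\tau(s)}(w)=\beta c(s)^2\,\delta_\eps\big(d^{ij}(s)+c(s)w\big)\,1_{\{r\le s\le T-\sigma\}}.
\]
These potentials are admissible, whatever the endpoints are. They vanish for $\tau\notin[r,S]$, where $S=T^2/\sigma$. Note that $S\le S_0$, and that
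\begin{equation}\label{S}
L_S=L+O(\log^2L),\qquad\log(\bar S/\bar r)\le\Lambda+\log^2L\le6\sqrt L .
\end{equation}

\smallskip\noindent{\it Step 2: proof of} (b).
By \eqref{replica}, \eqref{Dformula} and inclusion--exclusion, $\E[D(x)^n\mid\cG_T]$ is the average over $\mu_x^{\otimes n}$ of the sum of those terms of \eqref{exp} in which every particle appears. These terms are nonnegative and have at least $\lceil n/2\rceil$ blocks. By Lemma~\ref{L:block}(i) and \eqref{S}, $\Sigma_m\le(CL^{-1/2})^m$. This proves (b).

\smallskip\noindent{\it Step 3: proof of} (c).
We have
\begin{equation}\label{cov}
\E[D(x)D(x')\mid\cG_T]=\iint\mu_x(\di y)\mu_{x'}(\di y')\,Q,\qquad Q:=\bE^{\rm br}e^{\Gamma[r,T-\sigma]}-1,
\end{equation}
where under $\bE^{\rm br}$ the process $X$ is the difference of the two bridges. By Step 1, \eqref{two}, \eqref{intk}, \eqref{rate} and \eqref{S}, for all endpoints
\begin{equation}\label{Qup}
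0\le Q\le U[0,S]\int_r^S\kappa\le\Lambda/L+C\eta(L).
\end{equation}

For the lower bound, let $x=x'$ and $|y-y'|\le2L\sqrt T$. We keep only the interaction before time $\sigma$, and write
\[
Q\ge\int_r^\sigma\bE^{\rm br}\big[e^{\Gamma[r,s]}\beta\delta_\eps(X_s)\big]\di s .
\]
Up to time $s$, the law of $X$ has density $g_{2(T-s)}(y-y'-X_s)/g_{2T}(y-y')$ with respect to the free motion. When $s\le\sigma$ and $|X_s|\le C\eps\le C\sqrt\sigma$, this density is at least $1-CL^2\sqrt{\sigma/T}\ge1-1/L$. Therefore $Q\ge(1-1/L)(\bE_0e^{\Gamma[r,\sigma]}-1)$. Decomposing at the first point and using the lower bound in \eqref{rate}, we get
\[
\bE_0e^{\Gamma[r,\sigma]}-1\ge\Big(\frac{4\pi}{L_{\sigma/2}}-\frac C{L^2}\Big)\int_r^{\sigma/2}\kappa_-\ge\Lambda/L-C\eta(L).
\]
The last inequality uses \eqref{intk} and $L_{\sigma/2}=L+O(\log^2L)$. Together with \eqref{logL}, \eqref{far} and \eqref{Qup}, this proves (c).

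\smallskip\noindent{\it Step 4: proof of} (d).
By \eqref{far} and \eqref{Qup}, we may restrict \eqref{cov} to $|y-x|,|y'-x'|\le L\sqrt T$. Then $X_s$ is Gaussian with covariance at most $TI$, and its mean is at distance at least $L\sqrt T$ from the support of $\delta_\eps$. Hence $\bE^{\rm br}\delta_\eps(X_s)\le T^{-1}e^{-L^2/2}$. The first inequality in \eqref{two}, applied after the time change, gives $Q\le Ce^{-L^2/2}$.
\end{proof}

We can now state the rigorous form of \eqref{heur}. We omit the spatial variable when it plays no role.

\begin{corollary}[Rate equation]\label{C:rate}
For a step $(r,T)$, locally uniformly in $z\in\mathbb C$,
\begin{equation}\label{ode}
\E[M_r^z]=(L_r/L_T)^{\binom z2}\,\E[M_T^z]+O(\eta(L))\,\E[M_T^p].
\end{equation}
Moreover, for every $n$,
\begin{equation}\label{logstep}
\big\|\E[F_r-F_T\mid\cG_T]\big\|_n\le C\eta(L),\qquad\|F_r-F_T-D\|_n\le CL^{-1/2}.
\end{equation}
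\end{corollary}

\begin{proof}
By (b), the indicator of $\{|D|>1/2\}$ is negligible. Taylor's formula on the complement gives
\[
(1+D)^z=1+zD+\binom z2D^2+\binom z3D^3+O(D^4)+\negl .
\]
By (a), (b), (c) and \eqref{logL}, it follows that
\[
\E[(M_r/M_T)^z\mid\cG_T]=(L_r/L_T)^{\binom z2}+O(\eta(L))+\negl .
\]
Multiply by $M_T^z$ and take expectations. The negligible term is absorbed, because $\E[M_T^p]\ge1/\E[M_T^{-p}]\ge L^{-C}$. This proves \eqref{ode}. In the same way,
\[
F_r-F_T=D-\tfrac12D^2+\tfrac13D^3+\tfrac12\log(L_r/L_T)+O(D^4)+\negl,
\]
and \eqref{logstep} follows from (b), (c) and \eqref{logL}.
\end{proof}

\subsection{Local averages}

\begin{lemma}[Local averages]\label{L:ball}
Let $\rho$ be small, and put $\ell=l(\rho^2)$, $r=\rho^2e^{-\sqrt\ell}$ and $T=\rho^2e^{\sqrt\ell}$. Assume $\eps^2\le r$, and let $Y=\nu_\rho*M_0(0)$. Then, locally uniformly in $z\in\mathbb C$ and for every $n$,
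\begin{gather}
\E[Y^z]=\E[M_T^z]+O(\ell^{-1/2})\,\E[M_T^p],\label{ball1}\\
\big\|\log Y+\tfrac12\log\ell-F_T(0)\big\|_n+\big\|\nu_\rho*F_r(0)-F_T(0)\big\|_n\le C\ell^{-1/4}.\label{ball2}
\end{gather}
\end{lemma}

\begin{proof}
The pair $(r,T)$ is a step, and $L=\ell(1+O(\ell^{-1/2}))$. By Lemmas~\ref{L:crude} and~\ref{L:L2}, the variable $Y-\nu_\rho*M_r(0)$ is negligible, and so is $M_T(x)-M_T(0)$, uniformly over $|x|\le C\rho$. Proposition~\ref{P:step}(a) then gives
\[
Y=M_T(0)(1+\bar D)+\negl,\qquad\bar D:=\nu_\rho*D(0).
\]
We have $\E[\bar D\mid\cG_T]=0$. By Jensen's inequality, $(1+\bar D)^{\pm1}$ are tame and $\E[\bar D^n\mid\cG_T]\le CL^{-n/4}$ for even $n$. A first order Taylor expansion, with the errors treated as in Corollary~\ref{C:rate}, gives \eqref{ball1} and the bound on the first term of \eqref{ball2}. For the second term, \eqref{logstep} gives $\|F_r(x)-F_T(x)\|_n\le CL^{-1/4}$, and $F_T(x)-F_T(0)$ is negligible for $|x|\le C\rho$.
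\end{proof}

\section{Moments and the height field}\label{S:proof}

Write $r\prec T$ if $T$ is small and $\log(\bar T/\bar r)\ge\sqrt{L_T}$. In that case there is a chain $T=r_0>\dots>r_k=r$ in which every $(r_{j+1},r_j)$ is a step. To construct it, write $L_j=L_{r_j}$ and put $\bar r_{j+1}=\bar r_je^{-\sqrt{L_j}}$ as long as $\log(\bar r_j/\bar r)>5\sqrt{L_j}$. Then end with $r$. Since $\frac12\sqrt{L_j}\le L_{j+1}-L_j\le6\sqrt{L_j}$ and $r_{j+1}\le r_je^{-\sqrt{L_j}}$, for $a>1/2$, $b\ge0$ and $\gamma>0$ we have
\begin{equation}\label{sums}
\sum_{j<k}L_j^{-a}\log^bL_j\le CL_T^{1/2-a}\log^bL_T,\qquad\sum_{j<k}\big(L_j^2\sqrt{r_j}\big)^\gamma\le C\big(L_T^2\sqrt T\big)^\gamma .
\end{equation}

We work under the coupling \eqref{couple}. For $0<T<t$ put
\[
M_T^0:=g_T*Z_{t-T},\qquad F_T^0:=\log M_T^0+\tfrac12\log l(T).
\]
For fixed $T$, $\rho$ and $x$, we have $M_T(x)\to M_T^0(x)$ and $\nu_\rho*M_0(x)\to Z_t^\rho(x)$ in probability. By Lemma~\ref{L:crude}, the limits are positive, and the convergence extends to all complex powers and to the logarithms, in every norm $\|\cdot\|_n$.

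\subsection{Proof of Theorem~\ref{T:mom}}

Put $m_z(r)=L_r^{-\binom z2}\E[M_r^z]$. Since $\operatorname{Re}\binom z2=\binom p2-q^2/2$, equation \eqref{ode} reads
\begin{equation}\label{ode2}
m_z(r)=m_z(T)+O\big(\eta(L)L^{q^2/2}\big)\,m_p(T)\qquad\text{for a step }(r,T).
\end{equation}
First let $z=p$ be real, and fix a small $T_*$. For $r\prec T_*$, multiply the relations $m_p(r_{j+1})=m_p(r_j)(1+O(\eta(L_j)))$ along a chain. By \eqref{sums}, the ratio $m_p(r)/m_p(T_*)$ is bounded above and below. For the other values of $r$, and for $T_*$ itself, $L_r$ is bounded and Lemma~\ref{L:crude} applies to $\pm p$. Thus, locally uniformly in $p$,
\begin{equation}\label{order}
C^{-1}\le m_p(r)\le C\qquad\text{for all }0\le r\le t .
\end{equation}
Now sum \eqref{ode2} along a chain. Locally uniformly in the strip $|q|<1$, we get
\begin{equation}\label{cauchy}
|m_z(r)-m_z(T)|\le CL_T^{-(1-q^2)/2}\log^2L_T\qquad\text{for }r\prec T .
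\end{equation}

As $\eps\to0$ with $T$ fixed, $m_z(T)$ tends to $m_z^0(T):=l(T)^{-\binom z2}\E[(M^0_T)^z]$, which is an entire function of $z$. By \eqref{cauchy}, $m_z^0(T)$ converges locally uniformly in the strip as $T\to0$. Call the limit $\Psi(z)$. It is analytic, it is determined by $t$ and the law of the SHF, and it is positive on $\R$ by \eqref{order}. Moreover,
\begin{equation}\label{Psi}
|m_z^0(T)-\Psi(z)|\le C\,l(T)^{-(1-q^2)/2}\log^2l(T).
\end{equation}

For part (1), take $r=0$ in \eqref{cauchy}, and let first $\eps\to0$ and then $T\to0$. This gives $m_z(0)\to\Psi(z)$. The functions $m_z(0)$ are locally bounded in the strip, so the convergence is locally uniform by Vitali's theorem. For part (2), let $\eps\to0$ in \eqref{ball1}. With $T$ as in Lemma~\ref{L:ball}, and using \eqref{order}, we obtain
\[
\ell^{-\binom z2}\,\E[Z_t^\rho(0)^z]=m_z^0(T)+O\big(\ell^{-(1-q^2)/2}\big).
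\]
Now apply \eqref{Psi}. \qed

\begin{proof}[Proof of Corollary~\ref{C:llt}]
We have $\Psi(0)=1$. By Theorem~\ref{T:mom}, uniformly for $z$ near $0$,
\[
\log\E[Y^z]=\binom z2\log\ell+\log\Psi(z)+o(1).
\]
Cauchy's formula gives the mean and the variance. Taking $z=iq/\sqrt{\log\ell}$ gives the central limit theorem.

For \eqref{llt} we also need a bound for $|q|\ge1/2$. There $L_j^{q^2/2}\le L_r^{q^2/2-1/8}L_j^{1/8}$ along a chain from $T_*$ to $r$. So \eqref{ode2}, \eqref{order} and \eqref{sums} give $|m_z(r)|\le CL_r^{q^2/2-1/8}$. Using \eqref{ball1} in the case of the SHF, we find
\begin{equation}\label{highfreq}
|\E[Y^z]|\le C\ell^{\binom p2-1/8},\qquad\text{locally uniformly in }\{|q|\ge1/2\}.
\end{equation}
Let $\pi_\ell$ be the law of $\log Y-(p-\frac12)\log\ell$ under the measure $Y^p\,\di\P/\E[Y^p]$. On $|q|\le1/2$, its characteristic function is
\[
\ell^{-q^2/2}\big(\Psi(p+iq)/\Psi(p)+o(1)\big).
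\]
On compact subsets of $|q|\ge1/2$, it is $O(\ell^{-1/8})$ by \eqref{highfreq}. By Fourier inversion, $\sqrt{2\pi\log\ell}\int f\,\di\pi_\ell\to\int f$ for every continuous integrable $f$ whose Fourier transform has compact support. By the standard approximation argument for local limit theorems \cite[Chapter~10]{Bre92}, $\sqrt{2\pi\log\ell}\,\pi_\ell$ converges vaguely to Lebesgue measure. Finally, the probability in \eqref{llt} equals $\E[Y^p]\,\ell^{-p(p-1/2)}\int_{[a,b]}e^{-py}\pi_\ell(\di y)$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:kpz}}

The next estimate shows that scales below $T$ do not affect spatial averages of the height.

\begin{proposition}[Small scales average out]\label{P:avg}
Let $n\ge2$, $0<\gamma\le1/n$ and $r\prec T$. For $f\in L^1\cap L^2$,
\begin{equation}\label{avg}
\Big\|\int f\,(F_r-F_T)\Big\|_n\le CL_T^{-1/4}\|f\|_{L^1}+C\big(L_T^2\sqrt T\big)^\gamma\|f\|_{L^1}^{1-\gamma}\|f\|_{L^2}^\gamma .
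\end{equation}
For $\alpha>0$ and $\chi\in C_c^\infty(\R^2)$,
\begin{equation}\label{sob}
\E\|\chi(F_r-F_T)\|_{H^{-\alpha}}^2\le CL_T^{-1/2}.
\end{equation}
\end{proposition}

\begin{proof}
Take a chain from $T$ to $r$, and let $D_j$ be the field of Proposition~\ref{P:step} for the step $(r_{j+1},r_j)$. Write
\[
F_{r_{j+1}}-F_{r_j}=D_j+N_j+A_j,\qquad A_j:=\E[F_{r_{j+1}}-F_{r_j}\mid\cG_{r_j}].
\]
For each $x$, the $N_j(x)$ are martingale differences. By \eqref{logstep}, $\|A_j(x)\|_n\le C\eta(L_j)$ and $\|N_j(x)\|_n\le CL_j^{-1/2}$. Burkholder's inequality and \eqref{sums} give
\[
\Big\|\sum_j(N_j(x)+A_j(x))\Big\|_n\le C\Big(\sum_jL_j^{-1}\Big)^{1/2}+C\sum_j\eta(L_j)\le CL_T^{-1/4}.
\]

It remains to treat the $D_j$. Normalize $\|f\|_{L^1}=1$, and put $\omega_j=\min\{1,L_j^2\sqrt{r_j}\,\|f\|_{L^2}\}$. We use part (b) of Proposition~\ref{P:step} for $|x-x'|\le L_j^2\sqrt{r_j}$, and part (d) otherwise. For every $K$ this gives
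\[
\Big\|\int fD_j\Big\|_2^2\le C\iint_{|x-x'|\le L_j^2\sqrt{r_j}}|f(x)f(x')|\,\di x\,\di x'+CL_j^{-K}\le C\omega_j^2+CL_j^{-K}.
\]
All higher moments of $\int fD_j$ are bounded, by (b). The inequality $\|R\|_n^n\le\|R\|_2\|R\|_{2n-2}^{n-1}$, with $K=2n$, yields $\|\int fD_j\|_n\le C\omega_j^\gamma+CL_j^{-1}$. Summing over $j$ with \eqref{sums} proves \eqref{avg}.

For \eqref{sob} we use the identity
\[
\|\phi\|_{H^{-\alpha}}^2=c_\alpha\int_0^\infty a^{\alpha-1}e^{-a}\,\|g_a*\phi\|_{L^2}^2\,\di a .
\]
Apply \eqref{avg} with $n=2$, $\gamma<\min\{\alpha,1/2\}$ and $f_x=\chi\,g_a(x-\cdot)$. We have $\int\|f_x\|_{L^1}^2\di x\le C$ and $\int\|f_x\|_{L^2}^2\di x\le C/a$. By H\"older's inequality,
\[
\E\|g_a*(\chi(F_r-F_T))\|_{L^2}^2\le CL_T^{-1/2}(1+a^{-\gamma}).
\]
This is integrable against $a^{\alpha-1}e^{-a}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:kpz}]
(1) For fixed $T$, pointwise convergence in $L^2(\Omega)$ and Lemma~\ref{L:crude} give $F_T\to F_T^0$ in $L^2(\Omega;L^2_{\rm loc})$ as $\eps\to0$. So \eqref{sob} passes to the limit, and $F_T^0$ is Cauchy in $L^2(\Omega;H^{-\alpha}_{\rm loc})$ as $T\to0$. Define $\hh_t$ as its limit. It is stationary because $F^0_T$ is. Taking $r=0$ in \eqref{sob}, we obtain
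\[
\limsup_{\eps\to0}\E\|\chi(F_0-\hh_t)\|_{H^{-\alpha}}^2\le C\,l(T)^{-1/2}\qquad\text{for every small }T .
\]
Hence $h_\eps(t,\cdot)+\frac12\log l(\eps^2)\to\hh_t$ under the coupling \eqref{couple}. The same coupling serves for all $t$, and the sequence $\eps\to0$ is arbitrary. This proves the joint convergence in law.

(2) Let $r$ and $T$ be as in Lemma~\ref{L:ball}. Letting $\eps\to0$ in \eqref{ball2} gives, for every $x$,
\begin{equation}\label{ball3}
\big\|\log Z_t^\rho(x)+\tfrac12\log\ell-F_T^0(x)\big\|_n+\big\|\nu_\rho*F_r^0(x)-F_T^0(x)\big\|_n\le C\ell^{-1/4}.
\end{equation}
Since $F_T^0\to\hh_t$, this proves (2). It also shows that $\hh_t$ is measurable with respect to $Z_t$.

(3) Apply \eqref{avg} with $f=\nu_\rho(-\cdot)$ to the pair $0\prec r$, and let $\eps\to0$. By Fatou's lemma,
\[
\big\|\nu_\rho*(\hh_t-F_r^0)(0)\big\|_n\le C\ell^{-1/4}+C\big(\ell^2\sqrt r/\rho\big)^\gamma\le C\ell^{-1/4}.
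\]
Together with \eqref{ball3}, this proves \eqref{commute}. The variance asymptotics follow from Corollary~\ref{C:llt}, which also shows that $|\nu_\rho*\hh_t(0)|\to\infty$ in probability. By stationarity, the Borel--Cantelli lemma and Fubini's theorem, there is a sequence $\rho\to0$ along which, almost surely, $|\nu_\rho*\hh_t(x)|\to\infty$ for almost every $x$. For a signed measure, Lebesgue's differentiation theorem would give a finite limit almost everywhere.

(4) Fix $x$. Put $Y=Z_t^\rho(x)$ and $R=\nu_\rho*\hh_t(x)-\log Y-\frac12\log\ell$. The density in (4) is $Y'=\min\{Ye^R,\ell^{5/2}\}$. We have $\E Y=1$ and $\E[Y^2]\le C\ell$. By \eqref{commute}, $\P(|R|>\ell^{-1/8})$ decays faster than any power of $\ell$. Therefore, uniformly in $x$,
\[
\E|Y'-Y|\le C\ell^{-1/8}+\E\big[Y;\,Y>\ell^{5/2}\big]+\E\big[Y+\ell^{5/2};\,|R|>\ell^{-1/8}\big]\longrightarrow0 .
\]
Since $Z_t^\rho(x)\di x\to Z_t$ vaguely, the proof is complete.
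\end{proof}

\appendix
\section{Negative moments}\label{S:neg}

Let $\cN$ be the standard normal distribution function, and let $G$ be a standard Gaussian vector in $\R^j$. Ehrhard's inequality \cite{Ehr83} states that for convex sets $A,B\subset\R^j$ and $0<\lambda<1$,
\[
\cN^{-1}\big(\P(G\in\lambda A+(1-\lambda)B)\big)\ge\lambda\,\cN^{-1}\big(\P(G\in A)\big)+(1-\lambda)\,\cN^{-1}\big(\P(G\in B)\big).
\]

\begin{lemma}\label{L:neg}
Let $Y=\int u(s,x)\mu(\di x)$, where $\mu$ is a deterministic probability measure. For every $p>0$ there is $C$, depending only on $p$, such that $\E[Y^{-p}]\le C\,\E[Y^2]^C$.
\end{lemma}

\begin{proof}
Expand the white noise in an orthonormal basis, and let $Y_j$ be the conditional expectation of $Y$ given the first $j$ coordinates. Then $Y_j\to Y$ almost surely, so by Fatou's lemma it suffices to bound $\E[Y_j^{-p}]$. We may assume that $Y_j$ is not constant.

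By the Feynman--Kac formula, $Y_j$ is a mixture of exponentials of affine functions of these coordinates. Hence $\log Y_j$ is convex, and Ehrhard's inequality shows that
\[
\psi(y):=\cN^{-1}\big(\P(\log Y_j\le y)\big)
\]
is concave. Let $a=\log(C_0\E[Y^2])$, with $C_0$ a large absolute constant. The Paley--Zygmund inequality gives $\P(Y_j>1/2)\ge e^{-a}$, so $\psi(-\log2)\le2\sqrt a$. Markov's inequality gives $\P(Y_j>e^{9a})\le e^{-9a}$, so $\psi(9a)\ge4\sqrt a$. By concavity,
\[
\psi(-\log2-y)\le2\sqrt a-\frac y{5\sqrt a}\qquad\text{for }y\ge0 .
\]
Thus $-\log Y_j$ is stochastically dominated by $\log2+(10a+5\sqrt a\,G_1)_+$, where $G_1$ is standard normal. It follows that $\E[Y_j^{-p}]\le2^p\big(1+e^{(10p+25p^2/2)a}\big)$.
\end{proof}

\end{document}
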